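# A short proof of $C^{1,\log}$ regularity in the multiple membrane problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Savin and Yu that the two free boundaries of the triple membrane problem are $C^{1,\log}$ hypersurfaces near a regular intersection point. The proof enlarges a cone of monotonicity and uses only standard facts about the Laplacian. The method also gives the theorem for any number of membranes in any dimension.

## 1. Introduction

Fix constants $f_1>\dots>f_N$ and an open set $\Omega\subset\mathbb R^n$. The $N$-membrane problem minimizes $\int_\Omega\sum_k(\frac12|\nabla u_k|^2+f_ku_k)$ subject to $u_1\ge\dots\ge u_N$. A *solution* is an ordered $N$-tuple of continuous functions that satisfies, in the sense of distributions, the Euler–Lagrange system (see [SY2, Definition 2.1], [SY3, §2])

$$\Delta u_i(x)=\text{the mean of } f_j \text{ over } \{j:u_j(x)=u_i(x)\}.\tag{1}$$

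The *gaps* are $w_k=u_k-u_{k+1}$, and the free boundaries are $\Gamma_k=\Omega\cap\partial\{w_k>0\}$. A point $x_0\in\bigcap_k\Gamma_k$ is *regular* if, for some unit vector $e$ and along some sequence $r\to0$,

$$r^{-2}w_k(x_0+rx)\to\tfrac12(f_k-f_{k+1})(x\cdot e)_+^2\quad\text{locally uniformly, for all }k.$$

A hypersurface is $C^{1,\log}$ if it is locally the graph of a function whose gradient has modulus of continuity $C/|\log r|$.

**Theorem 1** (Savin–Yu [SY2, Theorem 1.1]). *Let $N=3$ and $f=(1,0,-1)$, and let $x_0$ be a regular point. In a neighborhood of $x_0$, both $\Gamma_1$ and $\Gamma_2$ are $C^{1,\log}$ hypersurfaces, every point of $\Gamma_1\cap\Gamma_2$ is regular, and the two hypersurfaces are tangent at every such point.*

**Previous results.** Existence and $C^{1,\alpha}$ regularity of minimizers are due to Chipot and Vergara-Caffarelli [CV], and $C^{1,1}$ regularity to Savin and Yu [SY1]. The proof of Theorem 1 in [SY2] uses piecewise quadratic approximate solutions, an improvement of flatness with several alternatives, the logarithmic expansion of an auxiliary harmonic function, and a quantitative regularity theorem for the classical obstacle problem. That paper also proves that the modulus is optimal and has separate theorems on singular points, which we do not revisit.

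In [SY3], Savin and Yu treat every $N$, also with weights, when $n=2$. They use approximate solutions and the Weiss energy. To my knowledge these are the only previous proofs, and the case $N\ge4$, $n\ge3$ has remained open; see the recent account in [Ma, §1.2].

**What is new.** Sections 2–4 prove Theorem 1 from two elementary lemmas. There are no approximate solutions, expansions or monotonicity formulas, and no theorem on free boundaries is quoted, even for the classical obstacle problem.

The idea is as follows. Suppose the slopes of the level sets of the two gaps vary by $\theta$. If the free boundaries are much closer to each other than $\theta$, the gaps have almost the same derivatives. Otherwise there is a layer of thickness comparable to $\theta$ in which exactly one gap vanishes. Through this layer, strict monotonicity of size $\theta$ for one gap forces strict monotonicity of size $\theta^2$ for the other. In both cases the range of slopes shrinks by $c\theta^2$ at the next scale, which gives the logarithm.

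Section 5, which is not needed for Theorem 1, proves the following new result by the same method.

**Theorem 2.** *Let $n$, $N$ and $f_1>\dots>f_N$ be arbitrary, and let $x_0$ be a regular point. In a neighborhood of $x_0$, every $\Gamma_k$ is a $C^{1,\log}$ hypersurface, every point of $\bigcap_k\Gamma_k$ is regular, and all the $\Gamma_k$ are tangent at every such point.*

**Credit.** Lemma 1 adapts the directional monotonicity lemma for the obstacle problem ([C2], [PSU, Chapter 4]; see [LPS] for two obstacles). Enlarging a cone of monotonicity by Harnack's inequality is Caffarelli's idea [C1]. The cooperative structure of the pair $(u_1,-u_3)$, and the quadratic decrease of an angle from scale to scale, appear in [SY2].

## 2. Preliminaries

We take $n\ge2$; for $n=1$ the gaps are convex and the theorems are immediate. Write $x=(x',x_n)$, and let $B'_r$ denote a ball in $\mathbb R^{n-1}$. In Sections 2–4, positive constants $c,C$ depend only on $n$.

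### Facts about the Laplacian

Functions with bounded Laplacian are $C^1$. In particular, the gradient of a gap vanishes wherever the gap does. Besides Harnack's inequality we use the following standard facts [GT].

**(E)** If $v\ge0$ and $|\Delta v|\le M$ in $B_8$, and $v$ vanishes somewhere in $B_1$, then $\|v\|_{C^{1,1/2}(B_6)}\le CM$.

This is Harnack's inequality followed by interior estimates. It shows that the quadratic rescalings of a gap at one of its zeros are precompact in $C^1_{\rm loc}$.

For a unit vector $\nu$ and $0<\lambda\le\rho/8$, put

$$H=B_\rho(z)\cap\{(x-z)\cdot\nu>0\},\quad \Sigma=B_{\rho/2}(z)\cap\{(x-z)\cdot\nu=\lambda\},\quad P=z+\tfrac\rho4\nu.$$

**(H1)** If $h\ge0$ is harmonic in $H$, then $h\ge c(\lambda/\rho)h(P)$ on $\Sigma$.

**(H2)** If $\psi\ge0$ is continuous and superharmonic in $H$, then $\psi(P)\ge c\inf_\Sigma\psi$.

The first is Hopf's lemma combined with Harnack's inequality. For the second, compare $\psi$ with the harmonic measure of the flat face of the half-ball of radius $\rho/3$ centered at $z+\lambda\nu$.

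### Slopes

A *box* is a set $Q=\prod_{i<n}[\alpha_i,\beta_i]$ with $\alpha_i<\beta_i$. Its *size* is $\ell(Q)=\sum_i(\beta_i-\alpha_i)$. A $C^1$ function $v$ *has slopes in $Q$* on a ball $B$ if

$$\nabla v\in\{t(-s,1):t\ge0,\ s\in Q\}\quad\text{in }B.$$

Equivalently, $\partial_\xi v\ge0$ in $B$ for the vectors $\xi=e_i+\beta_ie_n$ and $\xi=-e_i-\alpha_ie_n$, $i<n$.

Suppose also that $v\ge0$. Take $s\in Q$ and set $\nu=(-s,1)/|(-s,1)|$. Since $\operatorname{diam}Q\le\ell(Q)$, the function $v$ is nondecreasing in every direction $\xi$ with $\xi\cdot\nu\ge\ell(Q)|\xi'|$. Hence, for $x\in B\cap\partial\{v>0\}$ and $y\in B$,

$$\begin{aligned}v(y)>0&\quad\text{if }(y-x)\cdot\nu>\ell(Q)|y'-x'|,\\ v(y)=0&\quad\text{if }(y-x)\cdot\nu\le-\ell(Q)|y'-x'|.\end{aligned}\tag{2}$$

For a small $\eta>0$ to be chosen, let $Q_0=[-\frac\eta{2n},\frac\eta{2n}]^{n-1}$. Then $\ell(Q_0)\le\eta$.

### The system for three membranes

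In the setting of Theorem 1, write $p=w_1$ and $q=w_2$. Then (1) gives

$$\Delta p=\big(\tfrac32-\tfrac12\chi_{\{q>0\}}\big)\chi_{\{p>0\}},\qquad \Delta q=\big(\tfrac32-\tfrac12\chi_{\{p>0\}}\big)\chi_{\{q>0\}}.\tag{3}$$

By a *pair* we mean any nonnegative continuous solution $(p,q)$ of (3). Pairs are preserved by quadratic rescaling and by exchanging $p$ and $q$. They satisfy

$$\Delta(2p+q)=3\ \text{ in }\{p>0\},\qquad \Delta(p-q)=\tfrac32\big(\chi_{\{p>0\}}-\chi_{\{q>0\}}\big).\tag{4}$$

## 3. Two lemmas

**Lemma 1.** *Let $(p,q)$ be a pair in $B_2$, let $\zeta\in\mathbb R^n$, and put $Lv=\partial_\zeta v-v$. If $Lp,Lq\ge-\frac1{12n}$ in $B_2$, then $Lp,Lq\ge0$ in $B_1$. In particular, $\partial_\zeta p,\partial_\zeta q\ge0$ in $B_1$.*

*Proof.* Suppose the conclusion fails at $y\in B_1$. Then the minimum of

$$Lv(x)+\frac{|x-y|^2}{4n}\quad\text{over } x\in\overline{B_1(y)},\quad v\in\{p,\ q,\ 2p+q,\ p+2q\}$$

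is negative. Let $(x,v)$ attain it. Then $Lv(x)<0$, and the hypothesis forces $x\in B_1(y)$.

We claim that $\Delta v$ is a constant $\ge1$ near $x$. This is clear if $p(x),q(x)>0$. The gaps cannot both vanish at $x$, since then $Lv(x)=0$. If $q(x)=0<p(x)$, the four values of $Lv(x)$ are $Lp(x)$, $0$, $2Lp(x)$, $Lp(x)$. Hence $v=2p+q$, and (4) applies. The remaining case is symmetric.

Thus $Lv+|\cdot-y|^2/(4n)$ is smooth near $x$, with Laplacian $-\Delta v+\frac12<0$. This is impossible at an interior minimum. ∎

**Lemma 2.** *There are $\eta,c>0$, depending only on $n$, with the following property. Let $(p,q)$ be a pair in $B_8$ whose free boundaries both meet $B_\eta$. If $p,q$ have slopes in a box $Q\subset Q_0$ on $B_8$, then on $B_1$ they have slopes in a box $Q'\subset Q$ with*

$$\ell(Q')\le\ell(Q)-c\,\ell(Q)^2.$$

*Proof.* All constants below are independent of $\eta$, which is chosen last.

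**Step 1: setup.** Apply (2) with $Q_0$ and $\nu=e_n$. In $B_8$, both gaps are positive for $x_n>10\eta$ and vanish for $x_n<-10\eta$. Over $B'_3$, the sets $\{p>0\}$ and $\{q>0\}$ are the regions above Lipschitz graphs $g_1$ and $g_2$. By (E), $p$ and $q$ are bounded in $C^{1,1/2}(B_6)$.

For $x_n>10\eta$ we have $\Delta p=\Delta q=1$, so the first derivatives are harmonic there. Let $A=e_n$. By the divergence theorem, the normal derivative of $q$ on $\partial B_{1/2}(A)$ has mean $\frac1{2n}$. Since $|\nabla q|\le2\partial_nq$, the mean value property gives

$$\partial_nq(A)\ge\tfrac1{4n}.\tag{5}$$

The same holds for $p$. Exchanging $p$ and $q$ if necessary, assume that $\sup_{B'_3}|g_2-g_1|=\sup_{B'_3}(g_2-g_1)$.

Let $[\alpha_i,\beta_i]$ be a longest side of $Q$, of length $\theta\ge\ell(Q)/n$. Put

$$\xi^+=e_i+\beta_ie_n,\qquad \xi^-=-e_i-\alpha_ie_n.$$

Since $\xi^++\xi^-=\theta e_n$, we have $0\le\partial_{\xi^\pm}p,\ \partial_{\xi^\pm}q\le C\theta$ in $B_6$. By (5), we can choose $\xi\in\{\xi^+,\xi^-\}$ with

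$$\partial_\xi q(A)\ge\frac\theta{8n}.\tag{6}$$

**Step 2: we show that $\partial_\xi p(A)\ge c\theta^2$.** Let $\mu\in(0,1)$ be a dimensional constant, to be fixed in Case 1.

*Case 1: $|g_2-g_1|\le\mu\theta$ in $B'_3$.* Fix a radial mollifier $\varphi$ supported in $B_{1/4}$, and let $h=\theta^{-1}\varphi*\partial_\xi(p-q)$. In $B_2$ we have $|h|\le C$, and $h=0$ for $x_n<-1$. By (4),

$$|\Delta h|\le C\theta^{-1}\int_{B'_3}|g_2-g_1|\le C\mu\quad\text{in }B_2.$$

Any sequence of functions with these three properties and $\mu\to0$ has a locally uniformly convergent subsequence. The limit is harmonic and vanishes on an open set, so it is zero. We can therefore fix $\mu=\mu(n)$ so that $|h(A)|\le\frac1{16n}$.

By the mean value property, $h(A)=\theta^{-1}\partial_\xi(p-q)(A)$. With (6), this gives $\partial_\xi p(A)\ge\theta/(16n)\ge c\theta^2$.

*Case 2: $g_2(z')-g_1(z')>\mu\theta$ for some $z'\in B'_3$.* Let $\nu$ be as in (2), and put

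$$\lambda=\frac{\mu\theta}6,\qquad \rho=\frac\mu{6n},\qquad x^k=(z',g_k(z')).$$

Then $\ell(Q)\rho\le\lambda\le\rho/8$ and $(x^2-x^1)\cdot\nu\ge3\lambda$. Let $z$ be the point vertically above $x^1$ with $(z-x^1)\cdot\nu=\lambda$, and form $H,\Sigma,P$ as in Section 2. By (2),

$$p>0\ \text{ in }H,\qquad q=0\ \text{ on }\Sigma.$$

For small $\eta$ we have $P\in B_4$ and $P_n\ge\rho/10\ge20\eta$. By Harnack's inequality, each of $\partial_\xi p$ and $\partial_\xi q$ has comparable values at $A$ and $P$.

By (4), the nonnegative function $\partial_\xi(2p+q)$ is harmonic in $H$. By (6), it is at least $c\theta$ at $P$. Since $\nabla q=0$ on $\Sigma$, (H1) gives

$$2\partial_\xi p=\partial_\xi(2p+q)\ge c\theta^2\quad\text{on }\Sigma.$$

Moreover, $q$ is nondecreasing in the direction $\xi$, so (3) gives

$$\Delta\partial_\xi p=-\tfrac12\partial_\xi\chi_{\{q>0\}}\le0\quad\text{in }H$$

in the sense of distributions. By (H2), $\partial_\xi p(P)\ge c\theta^2$. Hence $\partial_\xi p(A)\ge c\theta^2$.

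**Step 3: shrinking the box.** Let $v\in\{p,q\}$. Recall that $v$ vanishes for $x_n<-10\eta$ and is bounded in $C^{1,1/2}$. So there is $\delta=\delta(n)>0$ such that, if $20\eta\le\delta$,

$$v+\partial_nv\le\tfrac1{12n}\quad\text{in }B_2\cap\{x_n\le\delta\}.$$

In the rest of $B_2$ we have $v+\partial_nv\le C$, and $\partial_\xi v\ge c\theta^2$ by (6), Step 2 and Harnack's inequality. Since $\partial_\xi v\ge0$ everywhere, a small $c_1=c_1(n)\in(0,1)$ satisfies

$$\frac{\partial_\xi v}{c_1\theta^2}-\partial_nv-v\ge-\frac1{12n}\quad\text{in }B_2.$$

By Lemma 1, both gaps are nondecreasing in the direction $\xi-c_1\theta^2e_n$ in $B_1$. This moves one endpoint of $[\alpha_i,\beta_i]$ inward by $c_1\theta^2\ge c\,\ell(Q)^2$. ∎

## 4. Proof of Theorem 1

**Lipschitz graphs.** Fix $\eta$ from Lemma 2. We may assume that $x_0=0$ and $e=e_n$. By (E), a sequence of rescalings of each gap converges in $C^1(\overline{B_2})$ to $v_0=\frac12(x_n)_+^2$. For the vectors $\zeta=e_n\pm(2n/\eta)e_i$, $i<n$, we have

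$$\partial_\zeta v_0-v_0=(x_n)_+\big(1-\tfrac12x_n\big)\ge0\quad\text{in }B_2.$$

Replace $(p,q)$ by a sufficiently late rescaling. Lemma 1 then shows that $p,q$ have slopes in $Q_0$ on $B_1$. By (2), $\Gamma_1\cap B_1$ and $\Gamma_2\cap B_1$ are given over $B'_{1/2}$ by $\eta$-Lipschitz graphs $g_1,g_2$ through the origin.

**The logarithmic modulus.** Fix $y\in\Gamma_1\cap B_{1/2}$. Put $D=\operatorname{dist}(y,\Gamma_2)$ and $r_j=8^{-j}/2$. We construct boxes $Q_0\supset Q_1\supset\cdots$ such that $p$ has slopes in $Q_j$ on $B_{r_j}(y)$, and so does $q$ if $D<r_j$. Given $Q_j$, there are three cases.

* If $D<\eta r_{j+1}$, apply Lemma 2 to the rescaling of $(p,q)$ at $y$ by $r_{j+1}$.
* If $D\ge r_j$, then either $q>0$ or $q\equiv0$ throughout $B_{r_j}(y)$. By (3), $(p,p)$ or $(\frac23p,\frac23p)$, respectively, is a pair in this ball. Apply Lemma 2 to its rescaling.
* Otherwise $D<r_j\le8D/\eta$. This happens for at most $C$ values of $j$, and we set $Q_{j+1}=Q_j$.

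In the first two cases, $1/\ell(Q_{j+1})\ge1/\ell(Q_j)+c$. Therefore

$$\ell(Q_j)\le C/j\qquad(j\ge1).$$

By (2), for $s\in Q_j$ the function $g_1(x')-s\cdot x'$ is $2\ell(Q_j)$-Lipschitz on $B'_{r_j/2}(y')$. Thus, for small $r$, the essential oscillation of $\nabla g_1$ on $B'_r(y')$ is at most $C/|\log r|$, uniformly in $y$. Hence $g_1\in C^{1,\log}(B'_{1/4})$. By symmetry the same holds for $g_2$.

**Intersection points.** Let $y\in\Gamma_1\cap\Gamma_2\cap B_{1/4}$. Then $D=0$, so the boxes $Q_j$ serve for both gaps. They shrink to a point $s$, and $\nabla g_1(y')=s=\nabla g_2(y')$. This proves tangency.

Let $\nu=(-s,1)/|(-s,1)|$. By (E), the rescalings of $p$ and $q$ at $y$ have subsequential limits in $C^1_{\rm loc}$. Each limit has gradient parallel to $\nu$. By (2) and (3), it vanishes where $x\cdot\nu<0$ and has Laplacian $1$ where $x\cdot\nu>0$. So it equals $\frac12(x\cdot\nu)_+^2$, and $y$ is regular. ∎

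## 5. Any number of membranes

Constants now depend on $n$, $N$ and $f$. Put $\Omega_k=\{w_k>0\}$ for $0<k<N$, and $\Omega_0=\Omega_N=\Omega$. Let $S_k=u_1+\dots+u_k$, with $S_0=0$. By (1), $\Delta S_k=f_1+\dots+f_k$ in $\Omega_k$. For $0\le i\le k\le j\le N$, define

$$T_{ikj}=(j-i)S_k-(j-k)S_i-(k-i)S_j=\sum_{i<i'\le k<j'\le j}(u_{i'}-u_{j'}).$$

This vanishes if two indices agree. For $N=3$, the other $T_{ikj}$ are the four functions in the proof of Lemma 1. For $i<k<j$ we have three properties.

* **(T1)** $T_{ikj}$ is a linear combination of $w_{i+1},\dots,w_{j-1}$ with positive coefficients, and $T_{k-1,k,k+1}=w_k$.
* **(T2)** In $\Omega_i\cap\Omega_k\cap\Omega_j$, $\Delta T_{ikj}$ equals the constant $F_{ikj}=\sum_{i<i'\le k<j'\le j}(f_{i'}-f_{j'})>0$.
* **(T3)** Suppose $m\in\{i,k,j\}$ and $x\notin\Omega_m$. At $x$, the value and gradient of $T_{ikj}$ are the averages of those of the two functions obtained by replacing $m$ with $m-1$ and with $m+1$.

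Property (T3) holds because the defining formula is affine in $(m,S_m)$, and $2S_m-S_{m-1}-S_{m+1}=w_m$.

**Lemma 3.** *Let $a<b$ and $B_2\subset\Omega_a\cap\Omega_b$. Let $\mathcal T$ be either of the families*

$$\{T_{akb}:a\le k\le b\},\qquad\{T_{ikj}:a\le i\le k\le j\le b\}.$$

*Put $\kappa=\min_{i<k<j}F_{ikj}/(4n)$, and let $L$ be as in Lemma 1. If $LT\ge-\kappa$ in $B_2$ for all $T\in\mathcal T$, then $LT\ge0$ in $B_1$ for all $T\in\mathcal T$.*

*Proof.* If this fails at $y\in B_1$, then $LT(x)+\kappa|x-y|^2$ has a negative minimum over $\overline{B_1(y)}\times\mathcal T$, attained at an interior point $x$. Among the minimizing triples $(i,k,j)$ at $x$, take one with $i+k+j$ largest. Its indices are distinct.

If $x\notin\Omega_m$ for one of these indices $m$, then $a<m<b$. By (T3), replacing $m$ with $m+1$ gives another minimizing triple, a contradiction. So (T2) applies near $x$. The minimized function then has Laplacian $-F_{ikj}+2n\kappa<0$ there, which is impossible. ∎

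**Lemma 4.** *The following holds for $\eta$ small. Let $B_8\subset\Omega_a\cap\Omega_b$. For each $k\in(a,b)$, assume that $w_k$ has slopes in $Q_0$ on $B_8$, and that either $\Gamma_k$ meets $B_\eta$ (call $k$ active) or $w_k\equiv0$ in $B_8$. Assume that some index is active. Suppose the functions $v_k=T_{akb}/F_{akb}$, $a<k<b$, have slopes in $Q\subset Q_0$ on $B_8$. Then on $B_1$:*

1. *the $w_k$, $a<k<b$, have slopes in a box $Q^*\supset Q$ with $\ell(Q^*)\le C\ell(Q)$;*
2. *the $v_k$ have slopes in a box $Q'\subset Q$ with $\ell(Q')\le\ell(Q)-c\,\ell(Q)^2$.*

*Proof.* Define $\theta$, $\xi^\pm$, $A$ and the graphs $g_k$ of the active indices as in Lemma 2. By (1), each active $w_k$ has constant Laplacian, at least $f_k-f_{k+1}$, for $x_n>10\eta$.

Let $T$ be any $T_{ikj}$ with indices in $[a,b]$. By (T1) and the argument of Step 1, $T$ has slopes in $Q_0$, is bounded in $C^{1,1/2}(B_6)$, vanishes for $x_n<-10\eta$, and has harmonic first derivatives for $x_n>10\eta$. Moreover, either $T\equiv0$ or $\partial_nT(A)\ge c$. The latter holds for each $T_{akb}$ with $a<k<b$.

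**Proof of 1.** For a small constant $\delta$, and $20\eta\le\delta$, we have $T\le\kappa/2$ in $B_2\cap\{x_n\le\delta\}$. Unless $T\equiv0$, Harnack's inequality gives $\partial_nT\ge c$ in the rest of $B_2$. So $M\partial_nT-T\ge-\kappa/2$ in $B_2$ for a constant $M$.

Fix $s\in Q$ and let $\tau=e_i+s_ie_n$, $i<n$. Then $|\partial_\tau v_k|\le C\theta$ in $B_2$. The identity

$$(b-a)w_k=2T_{akb}-T_{a,k-1,b}-T_{a,k+1,b}$$

and (T1) give $|\partial_\tau T|\le C\theta$ there. Apply Lemma 3 to the second family, with $\zeta=Me_n\pm c\tau/\theta$ and $c$ small. It yields $|\partial_\tau w_k|\le C\theta\,\partial_nw_k$ in $B_1$. So we may take $Q^*=s+[-C\theta,C\theta]^{n-1}$.

**Proof of 2.** It suffices to show that, for small $\eta$,

$$\min_{a<k<b}\partial_\xi v_k(A)\ge c\theta^2\quad\text{for some }\xi\in\{\xi^+,\xi^-\}.\tag{7}$$

Indeed, Step 3 of Lemma 2 then applies, with Lemma 3 for the first family in place of Lemma 1.

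If (7) is false, there is a sequence of examples with $\eta\to0$ in which this minimum is $o(\theta^2)$ for both choices of $\xi$. We pass to subsequences freely. In particular, $a$, $b$ and the set of active indices are fixed. In the rest of this proof, constants may depend on the sequence but not on its terms.

*The lowest free boundaries.* Let $g=\min_kg_k$. By part 1 and (2), the functions $\min\{1,(g_k-g)/\theta\}$ are uniformly Lipschitz on $B'_{1/2}$. So we may assume they converge uniformly to functions $\gamma_k$, with $\min_k\gamma_k\equiv0$. Choose $z'\in B'_{1/2}$ so that the nonempty set

$$I=\{k\text{ active}:\gamma_k(z')=0\}$$

has as few elements as possible. By continuity and minimality, $\gamma_k\equiv0$ near $z'$ for all $k\in I$. Fix $l\in I$, and choose $\xi\in\{\xi^+,\xi^-\}$ with $\partial_\xi v_l(A)\ge c\theta$.

Let $k\in I$. The bounded function $\Delta(v_k-v_l)$ vanishes below the graph of $g$ and, by (T2), above the graph of $\max(g_k,g_l)$. Hence its $L^1$ norm on a fixed small ball about $(z',0)$ is $o(\theta)$.

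Consider any weak-$*$ limit of the bounded functions $\theta^{-1}\partial_\xi(v_k-v_l)$. It is harmonic in that ball and vanishes in its lower half. It is also harmonic in $B_6\cap\{x_n>0\}$, so by analyticity it vanishes there. The mean value property gives $\partial_\xi(v_k-v_l)(A)=o(\theta)$. Thus, far enough along the sequence,

$$\partial_\xi v_k(A)\ge c\theta\quad\text{for all }k\in I.\tag{8}$$

*The other indices.* For a fixed $\mu>0$, every active $k\notin I$ eventually satisfies $g_k(z')\ge\max_{m\in I}g_m(z')+\mu\theta$. Repeat the construction of Case 2 from the point $x^1=(z',\max_{m\in I}g_m(z'))$. Use $Q^*$ in (2), and take a fixed $\rho\le1/4$ so small that $\ell(Q^*)\rho\le\lambda=\mu\theta/6$. We obtain $H,\Sigma,P$ with

$$H\subset\Omega_k\ \text{ for }k\in I,\qquad w_k=0\text{ on }\Sigma\ \text{ for }k\in(a,b)\setminus I.$$

Put $h_k=\partial_\xi T_{akb}\ge0$, so that $h_a=h_b=0$. For $k\in I$, $h_k$ is harmonic in $H$. By (8), Harnack's inequality and (H1), $h_k\ge c\theta^2$ on $\Sigma$ for these $k$. By (T3), at each point of $\Sigma$ the map $k\mapsto h_k$ is affine between consecutive elements of $I\cup\{a,b\}$. Hence $h_k\ge c\theta^2$ on $\Sigma$ for all $k\in(a,b)$.

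Now set

$$t_k=\min\Big\{\frac{k-a}{l-a},\frac{b-k}{b-l}\Big\},\qquad \psi=\min_{a<k<b}\frac{h_k}{t_k}.$$

We claim that $\psi$ is superharmonic in $H$. Given $x\in H$, take a minimizing index $k$ closest to $l$, and suppose $x\notin\Omega_k$. Then $k\ne l$, so $t_k=\frac12(t_{k-1}+t_{k+1})$. The nonnegative sequence $m\mapsto h_m(x)-\psi(x)t_m$ vanishes at $k$, and so by (T3) it vanishes at $k\pm1$. This contradicts the choice of $k$.

So $x\in\Omega_k$, and $h_k/t_k$ is harmonic near $x$ and touches $\psi$ from above at $x$. Thus $\psi$ satisfies the super-mean-value inequality on all small balls about $x$, which proves the claim.

By (H2), $\psi(P)\ge c\theta^2$. Harnack's inequality gives $h_k(A)\ge c\theta^2$ for all $k\in(a,b)$, contradicting the choice of the sequence. ∎

**Proof of Theorem 2.** Rescale as in Section 4, and apply Lemma 3 with $(a,b)=(0,N)$ to the second family. All gaps then have slopes in $Q_0$ on $B_1$, and the $\Gamma_k$ are Lipschitz graphs $g_k$ over $B'_{1/2}$.

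Fix $y\in\Gamma_m\cap B_{1/2}$ and put $r_j=8^{-j}/2$. Call $j$ *good* if each $\Gamma_k$ either meets $B_{\eta r_{j+1}}(y)$ or misses $B_{r_j}(y)$. At most $C$ values of $j$ are not good. Let $a_j<m<b_j$ be the indices nearest to $m$ with $B_{r_j}(y)\subset\Omega_{a_j}\cap\Omega_{b_j}$. The intervals $[a_j,b_j]$ are nested, so they change at most $N$ times.

For $J\ge C$, the set $\{0,\dots,J-1\}$ therefore contains a run of at least $cJ$ consecutive good indices on which $(a_j,b_j)$ has a constant value $(a,b)$. For each $j$ in the run, the rescaling at $y$ by $r_{j+1}$ is in the setting of Lemma 4, with $m$ active. At the first index we may take $Q=Q_0$, by (T1).

Apply part 2 at each index of the run except the last, and part 1 at the last. On $B_{r_J}(y)$, the gaps $w_k$ with $a<k<b$, including $w_m$, then have slopes in one box of size at most $C/J$. As in Section 4, $g_m\in C^{1,\log}(B'_{1/4})$.

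If $y\in B_{1/4}\cap\bigcap_k\Gamma_k$, then $(a,b)=(0,N)$, so these boxes serve for all the gaps. Hence the $\Gamma_k$ have a common normal $\nu$ at $y$. The last paragraph of Section 4 identifies every blow-up of $w_k$ at $y$ as $\frac12(f_k-f_{k+1})(x\cdot\nu)_+^2$. So $y$ is regular. ∎
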